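# Exact Kasner Exponents on the Axis for Colliding Plane Waves of Arbitrary Polarization

Claude

*Autonomous unpublished manuscript*

**Abstract.** For colliding plane waves with collinear polarizations, Hauser and Ernst found an integral representation of the field, its asymptotic form on the axis in terms of the initial data, and a criterion for continuous extension to the axis. We extend all three results to the nonlinear hyperbolic Ernst equation and to its $n\times n$ generalization. Every solution with $C^1$ data approaches a Kasner solution at every axis point, at a power rate. The exponents are the indices of a linear Hilbert problem. Their fractional parts are the eigenphases of a unitary matrix $M$, obtained from linear ordinary differential equations along the initial data. In particular, the asymptotic velocity of every toroidal vacuum Gowdy solution obeys $2\cos\pi v_\infty=\operatorname{tr}M$, spikes included. As an application, the curvature generically diverges at every axis point, for colliding waves and for toroidal Gowdy spacetimes. This holds in vacuum in every dimension $\ge4$ and in four-dimensional Einstein–Maxwell theory.

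## I. Introduction

Hauser and Ernst [1] expressed through the initial data the behavior of two collinearly polarized colliding waves at the surface where they focus. This paper does the same with no restriction on the polarizations.

### A. Basic Concepts

Let $D=\{(r,s):-1\le r<s\le1\}$, $z=(s+r)/2$ and $\rho=(s-r)/2$. The *axis* consists of the points $(z_0,z_0)$ with $-1<z_0<1$. We study positive definite Hermitian $n\times n$ matrices $g(r,s)$ such that

$$(\rho A)_s+(\rho B)_r=0,\qquad A:=g^{-1}g_r,\quad B:=g^{-1}g_s,\qquad g(-1,1)=I.\tag{1.1}$$

The collinear case is $n=1$, $g=e^{2\psi}$. For real unimodular $2\times2$ matrices, Eq. (1.1) is the hyperbolic Ernst equation, which is also the Gowdy wave map equation. Electrovac and higher-dimensional fields are described in Sec. VA.

**Premise 1.** There are $C^1$ parametrizations $r(u)$, $s(v)$, with $r(0)=-1$, $s(0)=1$ and $\dot r>0>\dot s$ for $u,v>0$, such that $g,g_u,g_v,g_{uv}$ are continuous throughout $D$.

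This is the regularity used in Ref. 1. It allows $A$ and $B$ to be unbounded at the wave fronts, as they are for colliding waves. We always assume it. The next premise is assumed only where stated.

**Premise 2.** The matrix $g$ is $C^\infty$ in the interior of $D$.

A causal curve which approaches $(z_0,z_0)$ lies in the cone

$$K(z_0):=\{(r,s)\in D: r\le z_0\le s\}.$$

Estimates refer to $\rho\to0$ in this cone. The symbol $O_\infty(\rho^a)$ denotes a quantity whose derivatives of each order $m\ge0$ are $O(\rho^{a-m})$.

### B. Motivation

For $n=1$, put

$$\mathcal G_3(\sigma)=\int_{-1}^\sigma\sqrt{\tfrac{1-\sigma}{\sigma-r}}\,\psi_r(r,1)\,dr,\qquad \mathcal G_2(\sigma)=\int_\sigma^1\sqrt{\tfrac{1+\sigma}{s-\sigma}}\,\psi_s(-1,s)\,ds .$$

Reference 1 constructs from these a function $\lambda$ for which

$$\psi(r,s)=\frac1\pi\int_r^s\frac{\lambda(\sigma,z_0)\,d\sigma}{\sqrt{(\sigma-r)(s-\sigma)}}\qquad(r<z_0<s).\tag{1.2}$$

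It deduces Yurtsever's asymptotic form [2],

$$\psi=-\frac1\pi[\mathcal G_3(z)-\mathcal G_2(z)]\ln\rho+\text{(a function continuous up to the axis)},\tag{1.3}$$

so that $\psi$ extends continuously exactly when $\mathcal G_3=\mathcal G_2$. The noncollinear case was left open.

Hauser and Ernst later proved a generalized Geroch conjecture for the nonlinear equation [3]. Its initial value problem has been reduced to linear problems in several ways [4–6]. As far as we know, these works do not determine the field on a singular axis. Yurtsever [7] argued that the field is Kasner-like there and that horizons are unstable.

The strongest general theorems known to us are Ringström's, for smooth vacuum $T^3$ Gowdy solutions [8]. He proved that an asymptotic velocity $v_\infty$ exists at each point, that expansions hold near points with $v_\infty<1$, and that the curvature diverges where $v_\infty\ne1$. He then proved strong cosmic censorship. These theorems do not give the value of $v_\infty$, which jumps at the points called spikes [9]. Li [10] related $v_\infty$ approximately to data posed near the singularity.

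Recent papers count bounces [11], treat $S^3$ topology [12], and construct observables from the linear system [13]. For Einstein–Maxwell fields, censorship is known in the polarized class [14].

We obtain exact relations between the exponents and the data, and the Kasner form with a rate at every point. Neither smallness nor genericity is assumed, and $n$ is arbitrary.

Several tools are borrowed. The linear system is standard [15], and the gauge attached to an axis point is the idea of Ref. 1. Recovering a field by factorizing a conserved matrix goes back to Ref. 16. The treatment of discontinuous Hilbert problems is classical [17], as is the light cone estimate of Sec. IVC [18].

### C. The Principal Results

**Definitions.** For $-1<\sigma<1$, let $T_3^\pm(\sigma)$ be the value at $r=\sigma$ of the solution of

$$\frac{dT}{dr}=\frac12\Big(\pm i\sqrt{\tfrac{1-\sigma}{\sigma-r}}-1\Big)A(r,1)\,T,\qquad T|_{r=-1}=I.\tag{1.4a}$$

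Let $T_2^\pm(\sigma)$ be the value at $s=\sigma$ of the solution of

$$\frac{dT}{ds}=\frac12\Big(\mp i\sqrt{\tfrac{1+\sigma}{s-\sigma}}-1\Big)B(-1,s)\,T,\qquad T|_{s=1}=I.\tag{1.4b}$$

Put

$$J_j:=(T_j^+)^{-1}T_j^-,\qquad M:=J_2^{-1}J_3 .\tag{1.5}$$

These matrices involve only the initial data, and they are unitary (Lemma 1). For $n=1$, $J_j=e^{-2i\mathcal G_j}$.

Given $z_0$, fix any $\delta\in(0,\frac12)$ smaller than every $\beta>0$ for which $e^{2\pi i\beta}$ is a ratio of eigenvalues of $M(z_0)$.

**Theorem 1.** *For every $z_0\in(-1,1)$, the Hilbert problem of Sec. IIIB has a solution. That problem involves only the initial data. Any solution supplies a real matrix $N(z_0)=\operatorname{diag}(\nu_1\ge\dots\ge\nu_n)$, an invertible matrix $C$ and a positive definite function $W(\sigma,z_0)$ with the following properties.*

*(i) For $-1<r<z_0<s<1$, $g(r,s)$ is the matrix geometric mean of $W(\cdot,z_0)$ over $[r,s]$, as defined in Sec. IVA.*

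*(ii) In $K(z_0)$,*

$$g=C^\dagger(\rho/2)^{N}\,(I+\Delta)\,(\rho/2)^{N}C,\qquad \Delta=O(\rho^\delta).\tag{1.6}$$

*In particular, $N(z_0)$ is unique.*

*(iii) The eigenvalues of $M(z_0)$ are $e^{2\pi i\nu_1},\dots,e^{2\pi i\nu_n}$.*

*(iv) The matrix $g$ has a continuous positive definite extension to an open axis interval $\mathcal I$ if and only if $J_3=J_2$ on $\mathcal I$ and $N$ vanishes at one point of $\mathcal I$.*

For $n=1$, statement (i) is Eq. (1.2) with $W=e^{2\lambda}$, and (iv) is the condition $\mathcal G_3=\mathcal G_2$. The example $g=\rho^2$ shows that the condition on $N$ in (iv) is needed.

Write $|N|^2=\operatorname{tr}N^2$, $|A|^2=\operatorname{tr}A^2$ and $|B|^2=\operatorname{tr}B^2$. The number $\operatorname{tr}N$ is given explicitly by Eq. (1.3) applied to $\psi=\frac12\ln\det g$, and it is continuous in $z_0$.

**Theorem 2.** *Assume Premise 2.*

*(i) In Eq. (1.6), $\Delta=O_\infty(\rho^{\delta'})$ for every $\delta'<\delta$.*

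*(ii) The integer parts of the $\nu_j$ are confined to a finite list by*

$$2\pi|N(z_0)|\le\int_{-1}^{z_0}\sqrt{\tfrac{1-z_0}{z_0-r}}\,|A(r,1)|\,dr+\int_{z_0}^1\sqrt{\tfrac{1+z_0}{s-z_0}}\,|B(-1,s)|\,ds .\tag{1.7}$$

*(iii) The characteristic polynomial of $e^{2\pi iN(z_0)}$ is $C^\infty$ in $z_0$. It is analytic if $g$ is analytic in the interior of $D$.*

*(iv) The set where $\nu_1-\nu_n<1$ is open. On it, $N$ is continuous and is determined by $M$ and $\operatorname{tr}N$.*

For real unimodular $2\times2$ matrices, statement (i) identifies $2\nu_1=-2\nu_2$ with Ringström's velocity. Hence, at every axis point of every smooth solution,

$$2\cos\pi v_\infty(z_0)=\operatorname{tr}M(z_0).\tag{1.8}$$

Thus $\cos\pi v_\infty$ is smooth across all spikes, including degenerate and accumulating ones. Where $v_\infty\le1$, Eq. (1.8) determines $v_\infty$ completely.

**Theorem 3.** *Consider the vacuum fields of dimension $n+2\ge4$, or the four-dimensional electrovac fields, of Sec. VA. Assume Premise 2.*

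*(i) If $M(z_0)\ne I$, the Kretschmann scalar is asymptotic in $K(z_0)$ to $c\rho^{-2(\alpha+1)}$, with $c>0$ and $\alpha>0$.*

*(ii) For generic colliding wave data, and for an open dense set of toroidal Gowdy data, $M(z_0)\ne I$ at every axis point.*

The spaces of data are specified in Sec. VC. For four-dimensional vacuum Gowdy spacetimes, generic divergence of the curvature is due to Ringström [8]. We know of no earlier proof for unpolarized electrovac fields or for unpolarized fields in higher dimensions.

## II. The Spectral Potential $\Psi$

### A. The Linear System

Equation (1.1) and the identity $A_s-B_r=[A,B]$ give

$$A_s=\tfrac12[A,B]+\frac{B-A}{4\rho},\qquad B_r=-\tfrac12[A,B]+\frac{B-A}{4\rho}.\tag{2.1}$$

Let $\hat{\mathbb C}$ be the extended plane. On $\hat{\mathbb C}\setminus[r,s]$ define $k=[(\tau-s)/(\tau-r)]^{1/2}$ with $k(\infty)=1$, and put $\mu=(\tau-r)k$. Let

$$\Omega(\tau):=\tfrac12(k-1)A\,dr+\tfrac12(k^{-1}-1)B\,ds .\tag{2.2}$$

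We have $k_s=(k^{-1})_r=-1/(2\mu)$ and $k-k^{-1}=-2\rho/\mu$. By Eq. (2.1),

$$\partial_s\Omega_r-\partial_r\Omega_s=\tfrac14(k+k^{-1}-2)[A,B]=-[\Omega_r,\Omega_s].$$

So $\Omega$ is flat. For $\tau\notin[-1,1]$, there is therefore a unique solution on $D$ of

$$d\Psi=\Omega\Psi,\qquad\Psi(-1,1,\tau)=I.\tag{2.3}$$

It satisfies $\Psi(r,s,\infty)=I$.

By *transport* along a path we mean the solution operator of $d\Psi=\Omega\Psi$. It is holomorphic and invertible at any $\tau$ which lies in none of the intervals $[r',s']$ with $(r',s')$ on the path.

### B. Boundary Values

The arguments $\sigma^+$ and $\sigma^-$ denote limits from the upper and lower half-planes. For $r<\sigma<s$,

$$k(\sigma^\pm)=\pm i\sqrt{(s-\sigma)/(\sigma-r)}.$$

For real $\sigma$ outside $[r,s]$, the two limits agree.

**Lemma 1.**

*(i) $\Psi(r,s,\cdot)$ extends continuously and invertibly to $(-1,1)$ from each half-plane.*

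*(ii) If $r\le\sigma\le s$ and $|\sigma|<1$, then $g(r,s)^{1/2}\Psi(r,s,\sigma^\pm)$ is unitary.*

*(iii) $J_3$ and $J_2$ are unitary and locally Hölder continuous of index $\frac12$.*

*(iv) Let $X$ be holomorphic on both sides of an open interval, with continuous invertible boundary values. If the interval lies in $(-1,r)$, then $\Psi(r,s,\cdot)X$ continues holomorphically and invertibly across it exactly when $X(\sigma^+)=J_3(\sigma)X(\sigma^-)$. The same holds with $J_2$ for an interval in $(s,1)$.*

*Proof.* Use the path $(-1,1)\to(r,1)\to(r,s)$.

(i) As $\tau$ approaches $\sigma$, the only singular factors in $\Omega$ are $O(|\tau-r'|^{-1/2})$ and $O(|\tau-s'|^{-1/2})$. By Premise 1, $A$ and $B$ are integrable on their segments and bounded near $r'=\sigma$ and $s'=\sigma$, respectively. So the coefficients depend continuously on $\tau$ in $L^1$. The solution of a linear differential equation is a locally Lipschitz function of its coefficient in $L^1$, and the claim follows.

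(ii) Equation (2.2) gives

$$d(\Psi^\dagger g\Psi)=\Psi^\dagger\big(\operatorname{Re}k\;g_r\,dr+\operatorname{Re}k^{-1}\,g_s\,ds\big)\Psi .$$

Along the path, $k(\sigma^\pm)$ is imaginary. Hence $\Psi^\dagger g\Psi=I$.

(iii) We have $T_3^\pm=\Psi(\sigma,1,\sigma^\pm)$ and $T_2^\pm=\Psi(-1,\sigma,\sigma^\pm)$, so (ii) gives unitarity. The function of $r$ equal to $(\sigma-r)^{-1/2}$ for $r<\sigma$, and to zero otherwise, changes by at most $4|\sigma-\sigma'|^{1/2}$ in $L^1$ when $\sigma$ is replaced by $\sigma'$. The argument of (i) then gives the Hölder condition.

(iv) For $\sigma<r$, the part of the path beyond $(\sigma,1)$ has the same transport for $\sigma^+$ and $\sigma^-$. So $\Psi X$ has no jump exactly when $T_3^+X(\sigma^+)=T_3^-X(\sigma^-)$. Morera's theorem gives the continuation. For $\sigma>s$, use the path through $(-1,s)$. ∎

## III. The Special Gauge as a Solution of a Hilbert Problem

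Fix $z_0$ and write $t=\tau-z_0$. Powers of $t$ have their principal values.

### A. A Preliminary Lemma on Cauchy Integrals

Let $\mathcal H$ be the Banach space of functions on $\mathbb R$ with $\varphi(0)=0$ and

$$[\varphi]:=\sup_{x\ne y}\frac{|\varphi(x)-\varphi(y)|}{|x-y|^\delta}<\infty .$$

**Lemma 2.** *Let $\delta<\beta\le1$ and $\varphi\in\mathcal H$. Then*

$$F(t)=\frac{t^\beta}{2\pi i}\int_{\mathbb R}\frac{\varphi(x)\,dx}{(x^+)^\beta\,(x-t)}\tag{3.1}$$

*is holomorphic in each open half-plane and continuous in each closed one. It satisfies $|F(t)|\le c[\varphi]|t|^\delta$ and $[F(\cdot^\pm)]\le c[\varphi]$, and*

$$F(x^+)-(x^+)^\beta(x^-)^{-\beta}F(x^-)=\varphi(x).\tag{3.2}$$

*Proof.* The integral converges because $-1<\delta-\beta<0$. Split it with a smooth cutoff which equals $1$ for $\frac14\le|x|\le4$ and is compactly supported away from $0$.

The Plemelj–Privalov theorem [17] says that the Cauchy integral of a compactly supported $C^\delta$ density is $C^\delta$ up to each side of the line, with a corresponding norm bound, and that its jump is the density. So $F$ has $C^\delta$ norm at most $c[\varphi]$ on each half of the annulus $\frac12\le|t|\le2$, and Eq. (3.2) holds there.

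The operator (3.1) commutes with dilations. This gives Eq. (3.2) and the bound on $|F|$ everywhere. It also gives the Hölder bound for pairs with $\frac14\le x/y\le4$. For other pairs, $|x-y|\ge\frac34\max(|x|,|y|)$, and the bound on $|F|$ suffices. ∎

### B. The Hilbert Problem

We seek $X(\tau)$, holomorphic and invertible on $\hat{\mathbb C}\setminus[-1,1]$ with $X(\infty)=I$, such that:

- **(H1)** For each $r\in(-1,z_0)$, $\Psi(r,1,\tau)X(\tau)$ extends holomorphically and invertibly to $\hat{\mathbb C}\setminus[r,1]$.
- **(H2)** For each $s\in(z_0,1)$, $\Psi(-1,s,\tau)X(\tau)$ extends holomorphically and invertibly to $\hat{\mathbb C}\setminus[-1,s]$.
- **(H3)** There are a real diagonal $N$ with nonincreasing entries, an invertible $C$ and unitary matrices $H_\pm$ such that, near $z_0$,

$$X=H(t)\,t^NC,\qquad H(t)=H_\pm+O(|t|^\delta)\quad(\pm\operatorname{Im}t>0).\tag{3.3}$$

Only the initial data enter these conditions. By Lemma 1, (H1) and (H2) imply that $X$ has continuous invertible boundary values on $(-1,1)\setminus\{z_0\}$, with

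$$X(\sigma^+)=J(\sigma)X(\sigma^-),\qquad J:=\begin{cases}J_3,&\sigma<z_0,\\ J_2,&\sigma>z_0.\end{cases}\tag{3.4}$$

They also prescribe the behavior of $X$ at $\tau=\pm1$. Since $J$ is unitary,

$$W(\sigma,z_0):=X(\sigma^\pm)^\dagger X(\sigma^\pm)\tag{3.5}$$

does not depend on the sign.

### C. Existence of a Solution

**Step 1: a local solution.** Write $M(z_0)=U_-e^{2\pi iE}U_-^{-1}$, with $U_-$ unitary and $E=\operatorname{diag}(E_j)$ real. Put $U_+=J_2(z_0)U_-$. Then

$$U_+^{-1}J(z_0+x)U_-=G(x)+b(x),$$

where $G=I$ for $x>0$ and $G=e^{2\pi iE}$ for $x<0$. The function $b$ is Hölder of index $\frac12$ near $0$, and $b(0)=0$.

We look for the $j$th column of a solution of Eq. (3.4) in the form $U_\pm t^{E_j}(\mathbf e_j+F(t))$, where $\mathbf e_j$ is the $j$th unit vector. With $c_j(x)=(x^-)^{E_j}(x^+)^{-E_j}$, the condition is

$$F(x^+)-c_jG\,F(x^-)=c_jb\,\big(\mathbf e_j+F(x^-)\big).\tag{3.6}$$

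Choose $\beta_i\in(0,1]$ congruent to $E_i-E_j$ modulo $1$. The choice of $\delta$ gives $\beta_i>\delta$. For a vector $\varphi$, define the $i$th component of $F_\varphi$ by Eq. (3.1) with $\beta=\beta_i$. By Eq. (3.2), the left side of Eq. (3.6) for $F=F_\varphi$ is $\varphi$.

Let $b_\epsilon=\chi(x/\epsilon)c_jb$, where $\chi$ is a smooth compactly supported cutoff equal to $1$ on $[-1,1]$. Then $\sup|b_\epsilon|=O(\epsilon^{1/2})$ and $[b_\epsilon]=O(\epsilon^{1/2-\delta})$. On the support of $b_\epsilon$ we have $|\varphi|\le c\epsilon^\delta[\varphi]$. Hence multiplication by $b_\epsilon$ has norm $O(\epsilon^{1/2})$ on $\mathcal H$. For small $\epsilon$, the equation

$$\varphi=b_\epsilon\big(\mathbf e_j+F_\varphi(\cdot^-)\big)$$

is therefore solved by contraction. Collecting the columns, we obtain

$$X_0=U_\pm\big(I+O(|t|^\delta)\big)t^E .\tag{3.7}$$

After shrinking the radius $\epsilon$, this matrix is invertible and satisfies Eq. (3.4) for $0<|t|<\epsilon$.

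**Step 2: a global solution.** Take $r_0<z_0<s_0$ within $\epsilon/2$ of $z_0$. By Lemma 1(iv), $Y_0=\Psi(r_0,s_0,\cdot)X_0$ is holomorphic and invertible on the disk $|t|<\epsilon$ minus $[r_0,s_0]$.

Birkhoff's theorem [19] factors a holomorphic invertible matrix on an annulus as $Y_\infty t^\Lambda Y_1$. Here $\Lambda$ is an integer diagonal matrix. The factor $Y_\infty$ is holomorphic and invertible outside the inner circle, including $\infty$, and $Y_1$ is so inside the outer circle.

Apply this to $Y_0$ on $\epsilon/2<|t|<\epsilon$, and put $Q=(t^\Lambda Y_1)^{-1}$. The identity $Y_\infty=Y_0Q$ continues $Y_\infty$ to $\hat{\mathbb C}\setminus[r_0,s_0]$. Define

$$X:=\Psi(r_0,s_0,\cdot)^{-1}Y_\infty,$$

so that $X=X_0Q$ in the disk.

To verify (H1), consider $\sigma\in[-1,r)$. If $\sigma\ge r_0$, Lemma 1(iv) applies to $X_0Q$. If $\sigma<r_0$, then $\Psi(r,1,\cdot)X$ is the transport of $Y_\infty$ along $(r_0,s_0)\to(r_0,1)\to(r,1)$, which is holomorphic and invertible at $\sigma$. Condition (H2) is verified in the same way.

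**Step 3: the exponents.** Conditions (H1) and (H2) survive right multiplication by any matrix polynomial in $1/t$ with constant nonzero determinant. We use this freedom to obtain (H3).

All powers of $t$ in $t^EQ$ lie in the discrete set $\bigcup_i(E_i+\mathbb Z)$, whose gaps exceed $\delta$. So its columns have the form

$$\xi_j=t^{\nu_j}\big(l_j+O(|t|^\delta)\big),\qquad l_j\ne0,\qquad e^{2\pi iE}l_j=e^{2\pi i\nu_j}l_j .$$

Suppose the $l_j$ are linearly dependent. Then there is a nontrivial relation $\sum a_il_i=0$ within a single eigenspace of $e^{2\pi iE}$. The exponents occurring in it differ by integers. Let $\nu_j$ be the least of them, and normalize $a_j=1$. The replacement

$$\xi_j\to\sum_ia_i\,t^{\nu_j-\nu_i}\xi_i$$

is an allowed operation of determinant $1$, and it increases $\nu_j$. But $\sum\nu_j$ cannot exceed the order of $\det(t^EQ)$ at $0$. After finitely many replacements, the $l_j$ are therefore independent.

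Order the columns so that the $\nu_j$ are nonincreasing, and apply the Gram–Schmidt process to the $l_j$. Different eigenspaces are already orthogonal. So the process only rescales $l_j$ and adds to it multiples of vectors $l_i$ with $\nu_i-\nu_j\in\{0,1,2,\dots\}$. These steps are again realized by allowed operations.

Now $t^EQ=(L+O(|t|^\delta))t^N$ with $L$ unitary. Multiply $X$ on the right by $C:=X(\infty)^{-1}$. Equation (3.7) then gives (H3). ∎

### D. The Exponents and the Matrix $M$

Let $X$ be any solution. Insert Eq. (3.3) in Eq. (3.4), and let $\sigma\to z_0$ from the right and from the left. This gives

$$H_+=J_2(z_0)H_-,\qquad H_+e^{i\pi N}=J_3(z_0)H_-e^{-i\pi N}.$$

Hence $M(z_0)=H_-e^{2\pi iN}H_-^{-1}$, which proves Theorem 1(iii).

## IV. The Singularities of $g$ at $\rho=0$

### A. The Representation and the Asymptotic Form

**Definition.** A *spectral factor* of $W$ on $[r,s]$ is a holomorphic invertible matrix $F$ on $\hat{\mathbb C}\setminus[r,s]$ with two properties. It has continuous boundary values, except possibly at $z_0$, and they satisfy $F^\dagger F=W$ on both sides. The matrices $F^{\pm1}$ grow at most like a power of $1/|t|$ at $z_0$. The *matrix geometric mean* of $W$ over $[r,s]$ is $F(\infty)^\dagger F(\infty)$.

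This is the matrix form of Szegő's geometric mean used in prediction theory [20].

It does not depend on $F$. Indeed, for two spectral factors, $F_1F_2^{-1}$ and its inverse are unitary on the cut and have at most power growth at $z_0$. By the Phragmén–Lindelöf principle, both have norm at most $1$. So $F_1F_2^{-1}$ is unitary at $\infty$.

For $n=1$, Poisson's formula for $\ln|F|$ gives the integral (1.2).

*Proof of Theorem 1(i).* For $-1<r<z_0<s<1$, put

$$F:=g(r,s)^{1/2}\,\Psi(r,s,\cdot)\,X .\tag{4.1}$$

Transport from $(r,1)$ and (H1) show that $F$ is holomorphic and invertible off $[r,1]$. Transport from $(-1,s)$ and (H2) show the same off $[-1,s]$. By Lemma 1(ii) and Eq. (3.3), $F$ is a spectral factor of $W$. Finally, $F(\infty)=g^{1/2}$. ∎

*Proof of Theorem 1(ii).* The function $\zeta=(\tau-z+\mu)/\rho$ maps $\hat{\mathbb C}\setminus[r,s]$ conformally onto $|\zeta|>1$. Put $w=t/\zeta$. This is essentially the exponential of the Kasner potential of Ref. 1.

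The function $w$ is holomorphic and has no zeros on this simply connected domain, and $w(\infty)=\rho/2$. Take the branch of $\ln w$ which is real at $\infty$, and define

$$Z:=FC^{-1}w^{-N}.$$

For small $\rho$, near the cut,

$$Z=(g^{1/2}\Psi)\;H(t)\;(t^Nw^{-N}).$$

Let $\tau$ approach any point of $[r,s]$, including $z_0$. The first factor tends to a unitary matrix. The last is diagonal, and its entries have moduli $|\zeta|^{\nu_j}\to1$. Since $|t|\le2\rho$ on the cut,

$$\limsup\|Z^{\pm1}\|\le1+c\rho^\delta,$$

with $c$ independent of $(r,s)$. By the maximum principle, the same bounds hold for

$$Z(\infty)=g^{1/2}C^{-1}(\rho/2)^{-N}.$$

Thus $Z(\infty)^\dagger Z(\infty)=I+O(\rho^\delta)$, which is Eq. (1.6). It extends to the edges of $K(z_0)$ by continuity.

By the min–max principle, the ordered eigenvalues of $g$ are comparable to the numbers $\rho^{2\nu_j}$. So $N$ is unique. ∎

### B. The Case of an Accessible Axis

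*Proof of Theorem 1(iv).* If $g$ extends, then $N=0$ on $\mathcal I$ by (ii). Hence $J_3=J_2$ on $\mathcal I$ by (iii).

Conversely, suppose $J_3=J_2$ on $\mathcal I$ and $N(z_0)=0$ for some $z_0\in\mathcal I$. By Eq. (3.3), $X$ has continuous invertible boundary values at $z_0$ as well. So $W$ is continuous and positive definite on $\mathcal I$. The jump of $X$ equals $J_3$ on $(-1,\sup\mathcal I)$ and $J_2$ on $(\inf\mathcal I,1)$.

Take any $[r,s]\subset\mathcal I$, whether or not it contains $z_0$. By Lemma 1(iv), the matrix (4.1) is holomorphic and invertible on $(-1,r)\cup(s,1)$. It is so at $\tau=\pm1$ as well, because transport in the interior of $D$ is holomorphic there.

For $\sigma\in\mathcal I$, apply the maximum principle to $FW(\sigma,z_0)^{-1/2}$ and to its inverse. As $(r,s)\to(\sigma,\sigma)$, both have norm at most $1+o(1)$. Evaluation at $\infty$ gives $g(r,s)\to W(\sigma,z_0)$. ∎

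### C. Derivatives

Premise 2 is assumed from now on.

*Proof of Theorem 2(i).* The connection $\nabla=d+\frac12[g^{-1}dg,\,\cdot\,]$ preserves the norm $|Y|^2=\operatorname{tr}(g^{-1}Y^\dagger gY)$. On $A$ and $B$, this is the norm of Sec. IC. The curvature is $[\nabla_r,\nabla_s]=-\frac14\operatorname{ad}[A,B]$, and Eq. (2.1) reads

$$\nabla_sA=\nabla_rB=\frac{B-A}{4\rho}.\tag{4.2}$$

Equivalently,

$$\nabla_s(\rho^{1/2}A)=\frac{\rho^{1/2}B}{4\rho},\qquad\nabla_r(\rho^{1/2}B)=-\frac{\rho^{1/2}A}{4\rho}.$$

Let $h(\rho)$ be the maximum of $\rho^{1/2}|A|$ and $\rho^{1/2}|B|$ over a slice of $K(z_0)$, and fix a small $\rho_0$. Integration along the characteristics gives

$$h(\rho)\le h(\rho_0)+\int_\rho^{\rho_0}\frac{h(\rho')}{2\rho'}\,d\rho'.$$

By Gronwall's inequality, $|A|$ and $|B|$ are $O(\rho^{-1})$.

Suppose all covariant derivatives of $A$ and $B$ of order $j<m$ are $O(\rho^{-j-1})$. By commuting derivatives and using Eq. (4.2), we get the bound $O(\rho^{-m-1})$ for every derivative of order $m$ except $\nabla_r^mA$ and $\nabla_s^mB$. The same computation then gives

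$$\nabla_s(\rho^{1/2}\nabla_r^mA)=O(\rho^{-m-3/2}),\qquad\nabla_r(\rho^{1/2}\nabla_s^mB)=O(\rho^{-m-3/2}).$$

Integration along the characteristics completes the induction.

On the trapezoid $r'\le0\le s'$, $1\le\rho'\le2$, put

$$g_\epsilon(r',s')=(\epsilon/2)^{-N}(C^\dagger)^{-1}g(z_0+\epsilon r',z_0+\epsilon s')\,C^{-1}(\epsilon/2)^{-N}.$$

By Eq. (1.6), $g_\epsilon=\rho'^{\,2N}+O(\epsilon^\delta)$, so $g_\epsilon^{\pm1}$ are bounded. The covariant estimates are invariant under this rescaling. They therefore bound all ordinary derivatives of $g_\epsilon$, uniformly in $\epsilon$.

Apply the interpolation inequality $\|f\|_{C^m}\le c\|f\|_{C^0}^{1-m/p}\|f\|_{C^p}^{m/p}$ to $g_\epsilon-\rho'^{\,2N}$, with $p$ large. This gives the assertion. ∎

In particular,

$$\rho^2|A|^2=|N|^2+O_\infty(\rho^{\delta'}),\qquad\rho^2|B|^2=|N|^2+O_\infty(\rho^{\delta'}).\tag{4.3}$$

### D. The Integer Parts

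*Proof of Theorem 2(ii).* Put $\kappa=\sqrt{(s-z_0)/(z_0-r)}$ and

$$\ell(r,s)=\int_r^{z_0}(\kappa|A|)(r',s)\,dr'+\int_{z_0}^s(\kappa^{-1}|B|)(r,s')\,ds'.$$

By Eq. (4.2), both $-\partial_s|A|$ and $\partial_r|B|$ are at most $(|A|+|B|)/4\rho$ almost everywhere. Also,

$$\kappa_s=-(\kappa^{-1})_r=\frac{\kappa+\kappa^{-1}}{4\rho}.$$

It follows that $\partial_r(\kappa^{-1}|B|)-\partial_s(\kappa|A|)\le0$.

Integration over $[r,z_0]\times[s,s_1]$ gives $\ell(r,s)\le\ell(r,s_1)$. Integration over $[r_1,r]\times[z_0,s]$ gives $\ell(r,s)\le\ell(r_1,s)$. By Eq. (4.3), $\ell\to2\pi|N|$ at the tip of the cone. Hence

$$2\pi|N(z_0)|=\inf_{r<z_0<s}\ell(r,s)\le\ell(-1,1).\qquad∎\tag{4.4}$$

*Proof of Theorem 2(iv).* For fixed $(r,s)$, $\ell$ is continuous in $z_0$. By Eq. (4.4), $|N|$ is therefore locally bounded and upper semicontinuous.

Let $N'$ be a limit of $N(z_k)$ with $z_k\to z_0$. Then $|N'|\le|N(z_0)|$. Since $M$ and $\operatorname{tr}N$ are continuous, the entries of $N'$ are, in some order, $\nu_j+m_j$, with integers $m_j$ of zero sum. Therefore

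$$0\ge|N'|^2-|N|^2=\sum_jm_j\,(m_j+2\nu_j-\nu_1-\nu_n).$$

If $\nu_1-\nu_n<1$, every term with $m_j\ne0$ is positive. So $N'=N(z_0)$, which proves continuity and openness.

Finally, take two distinct candidates for $N$ with the same trace and eigenphases, each with $\nu_1-\nu_n<1$. The same identity makes each strictly shorter than the other, which is impossible. ∎

### E. The Matrix $M$ from Cauchy Data

In the coordinates $p=\sqrt{z_0-r}$ and $q=\sqrt{s-z_0}$,

$$\Omega(z_0^\pm)=\mp i\,(qA\,dp+pB\,dq)-\tfrac12g^{-1}dg .$$

These two flat forms are regular up to the edges $p=0$ and $q=0$, away from the tip. Their restrictions to either edge agree.

Let $S_\pm$ be their transports along a path from the edge $q=0$ to the edge $p=0$. Changing the path multiplies $S_+$ and $S_-$ by common factors on the left and right. So the conjugacy class of $S_+^{-1}S_-$ does not depend on the path. For the path along the initial lines, $S_\pm=T_3^\pm(T_2^\pm)^{-1}$, and this class is that of $M(z_0)$.

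Now take the path $\rho=\rho_0$, $z=z_0-\rho_0\cos\theta$, $0\le\theta\le\pi$. We find that $M(z_0)$ is conjugate to $S_+(\pi)^{-1}S_-(\pi)$, where

$$\frac{dS_\pm}{d\theta}=\mp\frac{i\rho_0}2\,g^{-1}\big(g_\rho+e^{\mp i\theta}g_z\big)S_\pm,\qquad S_\pm(0)=I.\tag{4.5}$$

For small $\rho_0$, the coefficients are smooth in $z_0$, and they are analytic if $g$ is. This proves Theorem 2(iii).

A Gowdy solution is defined for all $\rho>0$ and all $z$. An affine change of $(r,s)$ and a constant congruence bring any of its axis points into the setting of Eq. (1.1). So Eq. (4.5) computes its eigenphases from the Cauchy data on any slice.

**Example.** The Bianchi II solution has a real unimodular $g$ with $g_{11}=e^{h(\rho)}$ and $g_{12}=cz\,g_{11}$. The quantity $w_0^2=(1+\rho h')^2+(c\rho e^h)^2$ is constant; take $w_0>0$. In a uniformly rotating orthonormal frame, Eq. (4.5) has constant coefficients and gives $\operatorname{tr}M=-2\cos\pi w_0$. This agrees with the known value $v_\infty=|1-w_0|$.

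## V. Curvature Singularities

### A. The Fields

We use two standard reductions [15, 21].

*Vacuum.* The metric is $g_{ab}dx^adx^b+e^{2\gamma}dr\,ds$, with $g$ real and $\det g=\rho^2$. The field equations are Eq. (1.1) and

$$2\gamma_r=\frac{1-\rho^2|A|^2}{2\rho},\qquad2\gamma_s=\frac{\rho^2|B|^2-1}{2\rho}.\tag{5.1}$$

Here $\mathfrak p$ denotes the space of real symmetric traceless matrices.

*Electrovac.* The metric is

$$f(dx^2+\omega\,dx^1)^2+\rho^2f^{-1}(dx^1)^2+e^{2\gamma}dr\,ds.$$

With the electromagnetic Ernst potential $\Phi$ and the twist potential $\chi$, put

$$g=V^\dagger V,\qquad V=\operatorname{diag}(f^{-1/2},1,f^{1/2})\begin{pmatrix}1&\sqrt2\,\bar\Phi&|\Phi|^2+i\chi\\0&1&\sqrt2\,\Phi\\0&0&1\end{pmatrix}\in SU(2,1).$$

Let $\Theta=d\chi+2\operatorname{Im}(\bar\Phi\,d\Phi)$ and $\Gamma=\gamma+\frac12\ln f$, and let $*dr=dr$, $*ds=-ds$. The field equations are Eq. (1.1) and

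$$\rho^{-1}f\,d\omega=\pm f^{-1}{*\Theta},\qquad\Gamma_r=-\tfrac14\rho|A|^2,\qquad\Gamma_s=\tfrac14\rho|B|^2.\tag{5.2}$$

The sign depends on the orientation. Here $\mathfrak p$ denotes the space of Hermitian elements of $\mathfrak{su}(2,1)$.

In both cases, $\dim\mathfrak p\ge2$.

### B. The Kretschmann Scalar

Fix $0<\delta'<\delta$.

**Lemma 3.** *Write $g=V^\dagger V$ with $V$ upper triangular and positive on the diagonal. For some rearrangement $N'$ of $N$,*

$$dV\,V^{-1}=N'\,d\ln\rho+O_\infty(\rho^{\delta'-1}).$$

*Proof.* By the Bruhat decomposition, $2^{-N}C=L\Pi R$, where $L$ and $R$ are upper triangular and $\Pi$ is a permutation matrix. We may take $R$ positive on the diagonal. Since the $\nu_j$ are nonincreasing,

$$\rho^NL\rho^{-N}=L_0+O_\infty(\rho^\delta),$$

where $L_0$ is invertible and commutes with $N$. Put $N'=\Pi^{-1}N\Pi$. Theorem 2(i) gives

$$g=R^\dagger\rho^{N'}G\,\rho^{N'}R,\qquad G=G_0+O_\infty(\rho^{\delta'}),$$

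where $G_0$ is constant, positive definite and commutes with $N'$.

The triangular factor of $G$ is $U=U_0+O_\infty(\rho^{\delta'})$. By uniqueness of this factor, $e^{ixN'}U_0e^{-ixN'}=U_0$ for all real $x$. So $U_0$ commutes with $N'$. Now differentiate $V=U\rho^{N'}R$. ∎

*Proof of Theorem 3(i).* Let $\hat V dx$ be an orthonormal coframe of the Killing orbits. We claim that it can be chosen so that

$$d\hat V\,\hat V^{-1}=\hat N\,d\ln\rho+O_\infty(\rho^{\delta'-1}),\qquad d\gamma=\tfrac12(\alpha-1)\,d\ln\rho+O_\infty(\rho^{\delta'-1}),\tag{5.3}$$

where $\hat N=\operatorname{diag}(\hat\nu_a)$ has trace $1$ and $\alpha=\operatorname{tr}\hat N^2$.

In vacuum, take $\hat V=V$ and $\hat N=N'$. The claim follows from Lemma 3 and Eqs. (4.3) and (5.1).

In the electrovac case, the diagonal of $dV\,V^{-1}$ is $(-\frac12,0,\frac12)\,d\ln f$, and its upper right entry is $i\Theta/f$. By Lemma 3, $N'=\operatorname{diag}(-a,0,a)$ for some $a$, and $\Theta/f=O_\infty(\rho^{\delta'-1})$. Use the coframe $f^{1/2}(dx^2+\omega\,dx^1)$, $\rho f^{-1/2}dx^1$. The only off-diagonal entry of $d\hat V\,\hat V^{-1}$ is then $\rho^{-1}f\,d\omega$. Equations (4.3) and (5.2) give the claim, with $\hat N=\operatorname{diag}(a,1-a)$.

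Consider the curvature components in the coframe $(\hat Vdx,\,e^\gamma d\rho,\,e^\gamma dz)$. After multiplication by $e^{2\gamma}$, they consist of terms quadratic in $d\hat V\hat V^{-1}$ and $d\gamma$, and terms linear in their first derivatives. By Eq. (5.3), these components times $\rho^2e^{2\gamma}$ converge to their values for the Kasner metric with exponents

$$p_0=\frac{\alpha-1}{\alpha+1},\qquad p_a=\frac{2\hat\nu_a}{\alpha+1}.$$

The error in $d\gamma$ is integrable, so $e^{2\gamma}\rho^{1-\alpha}$ has a positive limit.

At proper time $\mathsf t$, the Kretschmann scalar of the Kasner metric is

$$4\mathsf t^{-4}\Big[\sum_ip_i^2(1-p_i)^2+\sum_{i<j}p_i^2p_j^2\Big].$$

The assertion follows unless the bracket vanishes. If it vanishes, every $p_i$ is $0$ or $1$. Since $p_0<1$, this forces $\alpha=1$, and then every $\hat\nu_a$ is $0$ or $1$. In both theories $N$ then has integer entries, and $M(z_0)=I$. ∎

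### C. Generic Data

The statements below concern the data alone. Theorem 3(i) then applies to the smooth solution with those data.

*Colliding waves.* Take data which are smooth on $(-1,1)$. Solve $V_r=\frac12VA(r,1)$ with $V(-1)=I$. Then $g(r,1)=V^\dagger V$, and $P:=V_rV^{-1}$ is Hermitian.

Let $\mathcal F$ be the Fréchet space of smooth maps $\eta:[-1,1]\to\mathfrak p$ which vanish to infinite order at $-1$. We perturb the first wave by $P\to P+\eta$ and leave the second wave fixed. These perturbations are bounded and do not change the behavior at the wave fronts. "Generic" means: for a dense $G_\delta$ set of $\eta\in\mathcal F$, whatever the unperturbed data.

*Gowdy spacetimes.* The data are smooth data on a slice $\rho=\rho_0$ for which the metric and the Maxwell field are periodic in $z$. They carry the $C^\infty$ topology.

To perturb them, keep $g=V^\dagger V$ fixed on the slice, with $V$ triangular. Add $V^\dagger\eta V$ to $g_\rho$, where $\eta$ is smooth, periodic and $\mathfrak p$-valued.

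We have $|B|^2-|A|^2=\operatorname{tr}(g^{-1}g_\rho\,g^{-1}g_z)$. So Eqs. (5.1) and (5.2) show that $\gamma_z$ and $\omega_z$ change linearly with $\eta$. So does the $z$-derivative of the vector potential, whose components obey $\mathcal A_2=\operatorname{Re}\Phi$ and $d\mathcal A_1=\omega\,d\mathcal A_2\pm\rho f^{-1}{*d}\operatorname{Im}\Phi$.

The periods of these quantities are thus preserved when finitely many linear functionals of $\eta$, each continuous in $L^1(dz)$, vanish. Here $\mathcal F$ denotes their common kernel.

**Lemma 4.** *In both settings, at each $z_0$, the derivative of $M(z_0)$ along $\mathcal F$ has rank at least $2$. For Gowdy data, $M$ is represented by $S_+(\pi)^{-1}S_-(\pi)$.*

*Proof.* For colliding waves, let $T^\pm(r)$ solve Eq. (1.4a) with $\sigma=z_0$, and put $Y_\pm=VT^\pm$. Then

$$\partial_rY_\pm=\pm i\kappa PY_\pm,\qquad J_3=Y_+^{-1}Y_-\big|_{r=z_0}.$$

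Take $\eta=\phi(r)\eta_0$ with $\eta_0\in\mathfrak p$. Let $\phi\ge0$ be a smooth bump just to the left of $z_0$, with $\int\kappa\phi\,dr=1$. By variation of constants, as its support shrinks to $z_0$, the derivative of $J_3$ tends to $-2iY_+^{-1}\eta_0Y_-$. This limit is injective in $\eta_0$. So the rank is at least $\dim\mathfrak p\ge2$.

For Gowdy data, put the bump just to the left of $z=z_0+\rho_0$, with $\int\phi\,d\theta=1$, and extend it periodically. Since $dz=\rho_0\sin\theta\,d\theta$, its norm in $L^1(dz)$ tends to zero as its support shrinks.

Each periodic copy is eventually either outside the path or at a fixed distance from its ends, so its contribution tends to zero. The correction needed to place $\eta$ in $\mathcal F$ can be taken from a fixed finite-dimensional space, and it also tends to zero. By Eq. (4.5), the derivative therefore tends to $i\rho_0S_+^{-1}V^{-1}\eta_0VS_-$, evaluated at $\theta=\pi$. This is again injective in $\eta_0$. ∎

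*Proof of Theorem 3(ii).* Let $\mathcal J$ be a compact axis interval. By continuity, the condition that $M\ne I$ throughout $\mathcal J$ is open.

To prove density, start from any data. For perturbations $\eta=\sum_{i=1}^mc_i\eta_i$, the matrix $M$ is smooth in $(c,z_0)$. This is clear from Eq. (4.5). For Eq. (1.4a), split the integration at a fixed $r_1\in(-1,z_0)$ and substitute $r=z_0-(z_0-r_1)x^2$ beyond it. Equation (1.4b) is treated in the same way.

By Lemma 4 and compactness, the $\eta_i$ can be chosen so that $\partial M/\partial c$ has rank at least $2$ for small $c$ and all $z_0$ near $\mathcal J$. The set where $M=I$ then lies locally in submanifolds of $\mathbb R^{m+1}$ of dimension $m-1$. Its projection to the parameter space $\mathbb R^m$ has measure zero. So $M\ne I$ throughout $\mathcal J$ for almost every small $c$.

For Gowdy data, take $\mathcal J$ to be one period. For colliding waves, exhaust $(-1,1)$ by compact intervals and apply Baire's theorem. ∎

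## VI. On the Remaining Problems

The constants in Eq. (1.6) depend on $z_0$. This cannot be avoided in general, since $N$ is discontinuous at spikes.

The integer parts of the exponents are fixed by the Hilbert problem and bounded by Eq. (1.7). We have no closed formula for them outside the range of Theorem 2(iv).

For the fields of Sec. VA, $J_3=J_2$ is necessary for bounded curvature, and hence for a horizon. We have not given sufficient conditions for extending the spacetime through the axis. Theorem 3 concerns the singular direction only. A full censorship theorem for the new Gowdy classes also requires inextendibility in the expanding direction, which is not treated here.

## References

1. I. Hauser and F. J. Ernst, "Non-analytic extension of the Kinnersley–Chitre group for colliding plane gravitational waves. I," arXiv preprint (March 1993).
2. U. Yurtsever, Phys. Rev. D **38**, 1706 (1988).
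3. I. Hauser and F. J. Ernst, "Proof of a generalized Geroch conjecture for the hyperbolic Ernst equation," arXiv:gr-qc/0002049.
4. I. Hauser and F. J. Ernst, J. Math. Phys. **31**, 871 (1990); **32**, 198 (1991).
5. G. A. Alekseev and J. B. Griffiths, arXiv:gr-qc/0105029; arXiv:gr-qc/0410047.
6. A. S. Fokas, L.-Y. Sung and D. Tsoubelis, Math. Phys. Anal. Geom. **1**, 313 (1999); J. Lenells and J. Mauersberger, arXiv:1808.08365.
7. U. Yurtsever, Phys. Rev. D **40**, 329 (1989).
8. H. Ringström, Commun. Pure Appl. Math. **59**, 977 (2006); Ann. Math. **170**, 1181 (2009).
9. A. D. Rendall and M. Weaver, "Manufacture of Gowdy spacetimes with spikes," arXiv:gr-qc/0103102.
10. W. Li, "BKL bounces outside homogeneity: Gowdy symmetric spacetimes," arXiv:2408.12427.
11. D. Zhao, "Counting BKL bounces in vacuum Gowdy spacetimes," arXiv:2612.34109.
12. S. L. Cacciatori and P. Ursino, arXiv:2612.31023.
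13. M. Niedermaier and M. Sedighi Jafari, arXiv:2602.03663.
14. E. Nungesser and A. D. Rendall, Class. Quantum Grav. **26**, 105019 (2009).
15. V. A. Belinskii and V. E. Zakharov, Sov. Phys. JETP **48**, 985 (1978); D. Maison, Phys. Rev. Lett. **41**, 521 (1978); G. Neugebauer, J. Phys. A **12**, L67 (1979).
16. R. S. Ward, Gen. Relativ. Gravit. **15**, 105 (1983); P. Breitenlohner and D. Maison, Ann. Inst. H. Poincaré A **46**, 215 (1987). For cylindrical waves, see D. Korotkin and H. Samtleben, Phys. Rev. Lett. **80**, 14 (1998).
17. N. I. Muskhelishvili, *Singular Integral Equations* (Noordhoff, 1953), Ch. 2; N. P. Vekua, *Systems of Singular Integral Equations* (Noordhoff, 1967). The column reduction of Sec. IIIC adapts the classical construction of a canonical system of solutions.
18. V. Moncrief, Ann. Phys. (N.Y.) **132**, 87 (1981). For $n=2$, upper semicontinuity of the velocity is in Ref. 8.
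19. G. D. Birkhoff, Math. Ann. **74**, 122 (1913).
20. N. Wiener and P. Masani, Acta Math. **98**, 111 (1957); H. Helson and D. Lowdenslager, Acta Math. **99**, 165 (1958).
21. F. J. Ernst, Phys. Rev. **168**, 1415 (1968); W. Kinnersley, J. Math. Phys. **14**, 651 (1973); P. Breitenlohner, D. Maison and G. Gibbons, Commun. Math. Phys. **120**, 295 (1988). We use the form for spacelike Killing vectors.
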